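\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}
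\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dv}{div}
\newcommand{\sHom}{\mathcal{H}om}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}

\title[Hecke characters for quasi-modular forms]{Hecke characters for quasi-modular forms\\ on moduli spaces of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Quasi-modular forms, shtukas, coherent cohomology, Hecke operators, Hecke characters, Galois representations}
\subjclass{11F52, 11F25, 11G09, 11F80}

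\begin{abstract}
We prove a reciprocity law for quasi-modular forms, and more generally for the coherent cohomology of every automorphic vector bundle, on projective moduli spaces of $\cD$-shtukas with any number of legs. The Hecke operator attached to a divisor turns out to be a polynomial function of an equation of that divisor, of degree bounded linearly in the weight.

\noindent
As a consequence, every nonzero system of eigenvalues of the operators $T_v$ is an algebraic Hecke character and comes from a compatible system of one-dimensional Galois representations. This holds in all weights and all cohomological degrees, and for torsion classes.
\end{abstract}

\maketitle

\section{Introduction}

A classical quasi-modular form of weight $k$ and depth at most $\ell$ is a section of the bundle $\Sym^\ell\cH^1_{\rm dR}\otimes\omega^{k-\ell}$ on a modular curve. If it is an eigenform, its Hecke eigenvalues are traces of Frobenius in a Galois representation. The same is expected for every eigenclass in the coherent cohomology of a Shimura variety. This is known in many cases, through congruences with forms that occur in \'etale cohomology (see \cite{DS} and \cite{GK}).

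Over a global function field $K$ of characteristic $p$ the expected answer has a different shape. If $v$ is a place with residue field of order $q_v$, the Hecke polynomial of $\GL_n$,
\[ Y^n-T_{v,1}Y^{n-1}+q_vT_{v,2}Y^{n-2}-\cdots, \]
reduces modulo $p$ to $Y^{n-1}(Y-T_v)$, where $T_v:=T_{v,1}$. So the eigenvalues of the $T_v$ on forms with values in characteristic $p$ should be the values of a \emph{character}. For cuspidal Drinfeld modular eigenforms this is a theorem of B\"ockle \cite{B2}, who attaches to each of them an algebraic Hecke character. Bandini, Valentino and de Vries \cite{BVV} defined Hecke operators on Drinfeld quasi-modular forms and showed that their eigenvalues are twists of those of modular forms.

B\"ockle's proof passes through his Eichler--Shimura isomorphism, which rests on the uniformization of Drinfeld modular curves and on harmonic cocycles. The analogues of general Shimura varieties are the moduli spaces of shtukas with several legs, and we know of no comparable description of their coherent cohomology.

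The goal of this paper is to prove the reciprocity law for these spaces, whenever they are projective. The method is direct and uses no comparison with another cohomology theory. After a computation with Drinfeld quasi-modular forms, which shows what to look for (Section \ref{s:Drinfeld}), we introduce shtukas (Section \ref{s:Sht}) and their Hecke operators (Section \ref{s:Hecke}). The main ingredient is a residue formula for the equation defining a morphism of shtukas (Section \ref{s:Res}). The consequences for eigenvalues are drawn in Section \ref{s:Eigen}.

\subsection{Hecke operators}
Let $X$ be the curve over $\F_q$ with function field $K$, and let $\cD$ be an order in a central simple $K$-algebra of dimension $n^2$. Let $M$ be a moduli space of $\cD$-shtukas of level $I$ with disjoint minuscule legs $x_1,\dots,x_r\in X(R)$, where $R$ is a noetherian local $\F_q$-algebra. We assume that the shtukas of each degree form a smooth projective $R$-scheme (hypothesis {\bf PH} below). This covers the Drinfeld--Stuhler varieties, and any number of legs if the algebra is ramified enough.

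Let $\cV$ be an automorphic vector bundle on $M$. Two integers $w,m\geqslant0$ measure its size: after a twist by $\det^m$, it comes from a polynomial representation of degree at most $w$. For quasi-modular forms of weights $k_1,\dots,k_r$ one can take $m=0$ and $w=\sum k_j$. Fix a modulus $\m$ containing the level and the places met by the legs. For an effective divisor $\Delta$ prime to $\m$ there is a Hecke operator $T_\Delta$, and we put
\[ \bA(\Delta):=\{a\in H^0(X,\cO(\Delta))\,:\,a\equiv1\!\!\pmod \m\},\qquad \nu(a):=\prod_{j=1}^r a(x_j)\in R^\times. \]
The set $\bA(\Delta)$ is an affine space over $\F_q$ whose dimension grows with $\deg\Delta$.

\begin{thm}[Theorem \ref{t:Poly}]\label{t:Intro1}
There is a constant $C$, depending only on $M$ and $\m$, such that for all $\cV$, all $i$ and all $\Delta$ of large degree the function
\[ \bA(\Delta)\longrightarrow\End_R H^i(M,\cV),\qquad a\longmapsto \nu(a)^m\,T_{\Delta+\dv a} \]
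is a polynomial of degree at most $W:=w/n+C$.
\end{thm}

\subsection{Eigenvalues}
Suppose that $\m$ also contains the bad places of $\cD$ and of the moduli problem. Let $\T$ be the $R$-algebra of endomorphisms of $H^i(M,\cV)$ generated by the $T_v$ with $v\nmid\m$. It is commutative.

\begin{thm}[Theorem \ref{t:Char} and Corollary \ref{c:Galois}]\label{t:Intro2}
Let $\chi:\T\to\bk$ be a homomorphism to an algebraically closed field which does not kill every $T_v$. Then $\chi(T_v)=0$ for at most $W$ places $v\nmid\m$, and $v\mapsto\chi(T_v)$ is an algebraic Hecke character. Consequently there is a compatible system of characters $\rho_\lambda$ of the Weil group of $K$ such that
\[ \rho_\lambda(\Frob_v)=\lambda(\chi(T_v))\quad\text{for almost all }v. \]
\end{thm}

No regularity of the weight is needed, and the eigensystem may come from $R$-torsion classes. It is expected that $T_v$ is injective on Drinfeld cusp forms of prime level (see \cite[Remark 5.16]{BVV}). In our setting we obtain the following.

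\begin{thm}[Theorem \ref{t:Inj}]\label{t:Intro3}
Suppose that $R$ is an algebraically closed field, and that $M$ is a Drinfeld--Stuhler variety or, more generally, has a rigid place (Definition \ref{d:Rigid}). Then Theorem \ref{t:Intro2} applies to every eigenclass in $H^i(M,\cV)$, and almost all $T_v$ are bijective on any given finite-dimensional $\T$-stable subspace.
\end{thm}

We close this Introduction with some words on scope and on earlier work. Projectivity is essential to our proof, and the only non-projective case we treat is that of Section \ref{s:Drinfeld}. For $n>2$ we say nothing about the operators $T_{v,i}$ with $1<i<n$, which do not appear in the Hecke polynomial modulo $p$. The closest result known to us is \cite{B2}. Hartl and Yu \cite{HY} compare the eigensystems of Drinfeld modular forms of any rank, modulo a prime, with those of an inner form. Summing over all linear maps rather than over isogenies is the idea behind Godement--Jacquet integrals. Our residue formula is a relative version of the Euler--Jacobi theorem, in the Koszul form of \cite{GH}; over a point it reduces to the lemma underlying the Chevalley--Warning theorem. The passage from polynomial functions to characters is a variant of \cite[Proposition 10.1]{DTV}.

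\section{Polynomial functions and Drinfeld quasi-modular forms}\label{s:Drinfeld}

\subsection{Polynomial functions}
Let $\bA$ be an affine space of dimension $h$ over $\F_q$, with coordinates $y_1,\dots,y_h$. A function $F$ from $\bA$ to an $\F_q$-vector space has a unique expression $\sum_\alpha F_\alpha y^\alpha$ with $0\leqslant\alpha_j\leqslant q-1$. Its \emph{degree} is the largest $|\alpha|$ with $F_\alpha\neq0$. This is also the least degree of a polynomial representing $F$.

\begin{lem}\label{l:RM}
If $\sum_{a\in\bA}Q(a)F(a)=0$ for all $Q\in\F_q[y_1,\dots,y_h]$ of degree less than $(q-1)h-W$, then $\deg F\leqslant W$.
\end{lem}

\begin{proof}
Choose $\alpha$ with $F_\alpha\neq0$ and $|\alpha|$ maximal, and let $Q=\prod y_j^{q-1-\alpha_j}$. A monomial has nonzero sum over $\bA$ only if all its exponents are positive multiples of $q-1$. The monomials of $QF$ have degree at most $(q-1)h$, so $\sum_aQ(a)F(a)=(-1)^hF_\alpha\neq0$. Hence $(q-1)h-|\alpha|\geqslant(q-1)h-W$.
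\end{proof}

\subsection{The case $\Gamma_0(\n)$}
In this subsection only, let $A=\F_q[T]$. Write $C_a(y)$ for the Carlitz polynomial of $a\in A$ and $u$ for the usual parameter at infinity. The space $\widetilde M$ of Drinfeld quasi-modular forms for $\Gamma_0(\n)$ of weight $k$, fixed type and bounded depth is finite-dimensional, by the $E$-expansion of \cite[Section 3]{BVV}. So there is $J\geqslant 1$ such that $f=\sum c_j(f)u^j\in\widetilde M$ is determined by $c_0(f),\dots,c_J(f)$. Let $\n'$ be the product of $\n$ and of the primes of norm at most $J$. For monic $a$ prime to $\n'$, define $T_a$ from the $T_\wp$ by complete multiplicativity.

\begin{prop}\label{p:Drinfeld}
For such $a$, for $f\in\widetilde M$ and for $1\leqslant j\leqslant J$, we have $c_0(T_af)=a^kc_0(f)$ and
\[ c_j(T_af)=a\sum_{i\geqslant1}c_i(f)\cdot\big(\text{coefficient of }y^{i-1}\text{ in }C_a(y)^{j-1}\big). \]
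In particular, $T_a$ is a polynomial of degree at most $\max\{k,J\}$ in the coefficients of $a$.
\end{prop}

\begin{proof}
Put $\delta_bf(z)=f(bz)$ and $U_bf(z)=\sum_{Q\bmod b}f((z+Q)/b)$. We have $T_\wp=\wp^k\delta_\wp+U_\wp$ and $U_\wp\delta_\wp=0$ by \cite[Section 5.3]{BVV}, and operators at different primes commute. Hence $T_a=\sum_{bb'=a}b^k\delta_bU_{b'}$.

Now $U_a(u^i)=\sum Y^{-i}$, where $Y$ runs over the roots of $C_a(Y)=1/u$. Since $C_a'=a$,
\[ \sum_{i\geqslant1}U_a(u^i)\,y^{i-1}=\sum_Y\frac1{Y-y}=\frac{a}{1/u-C_a(y)}=a\sum_{j\geqslant1}C_a(y)^{j-1}u^j. \]
Moreover $U_{b'}(1)=0$ for $b'\neq1$, and $u^{J+1}$ divides $\delta_bu$ for every monic divisor $b\neq1$ of $a$. The formulas follow. The last claim holds because $a\mapsto C_a$ is $\F_q$-linear.
\end{proof}

Formulas of this kind for the first coefficient are due to Armana \cite{Ar}. The proposition is the statement of Theorem \ref{t:Intro1} for $X=\mathbb P^1$, $\m=\n'\infty$ and $m=0$, so the proof of Theorem \ref{t:Char} applies to $\widetilde M$ too; for cusp forms its conclusion is contained in \cite{B2}. The spaces considered from now on have no cusps, hence no expansions, and need a different argument.

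\section{Shtukas and quasi-modular forms}\label{s:Sht}

\subsection{The moduli space}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, with function field $K$. For an $\F_q$-scheme $S$, let $\Fr$ be its $q$-Frobenius and let $\sigma=\mathrm{id}_X\times\Fr$. We fix:
\begin{enumerate}[(i)]
\item an $\cO_X$-order $\cD$ in a central simple $K$-algebra $D$ of dimension $n^2$, and a two-sided fractional ideal $\cJ$ which is locally of the form $\Pi\cD=\cD\Pi$ with $\Pi\in D^\times$;
\item a finite set of places $\Sigma_0$, outside which $\cD$ is Azumaya and $\cJ=\cD$;
\item a nonzero effective divisor $I$, near which $\cJ=\cD$;
\item a noetherian local $\F_q$-algebra $R$, points $x_1,\dots,x_r\in X(R)$ avoiding $\Sigma_0$ and $I$ and having pairwise disjoint graphs $\Gamma_j$, and isomorphisms $x_j^*\cD\simeq M_n(R)$;
\item for each $j$, a sign and an integer $0<\mu_j<n$. We put $e:=\sum_j\mu_j(n-\mu_j)$.
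\end{enumerate}

\begin{defin}
A \emph{shtuka} $\cE$ over an $R$-scheme $S$ consists of:
\begin{enumerate}[{\bf 1.}]
\item locally free right $\cD\boxtimes\cO_S$-modules $E_0,\dots,E_r$ of rank one on $X\times S$;
\item for each $j$, an inclusion $E_j^-\subset E_j^+$ whose quotient is a locally free $\cO_{\Gamma_j}$-module of rank $n\mu_j$, where $(E_j^-,E_j^+)$ is $(E_{j-1},E_j)$ or $(E_j,E_{j-1})$ according to the $j$-th sign;
\item an isomorphism $\tau:\sigma^*E_0\otimes_\cD\cJ\to E_r$;
\item a trivialization of $E_0$ over $I\times S$ compatible with $\tau$ (the \emph{level structure}).
\end{enumerate}
A \emph{chain map} $\vp:\cE'\to\cE$ is a family of linear maps $\vp_j:E_j'\to E_j$ compatible with the inclusions. It is a \emph{morphism} if it also commutes with $\tau$.
\end{defin}

The reduced norm attaches a line bundle $\Nrd E$ to a locally free module $E$ of rank one, and a map $\Nrd\vp:\Nrd E'\to\Nrd E$ to a linear map $\vp$. We have $\Nrd E_j^+=(\Nrd E_j^-)(\mu_j\Gamma_j)$. Let $M=\coprod_{d\in\Z}M^d$ be the moduli stack of shtukas, where $d=\deg\Nrd E_0$. We assume throughout:

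\smallskip
\noindent{\bf PH (Projectivity Hypothesis)}: every $M^d$ is a smooth projective $R$-scheme of pure relative dimension $e$.
\smallskip

Fix a nonzero effective divisor $\Delta_0$ prime to $I$. Twisting by $\cO(\Delta_0)$ gives $M^d\simeq M^{d+n\deg\Delta_0}$. Hence there is an integer $c\geqslant1$ such that every $M^d\times_RM^{d'}$ is covered by $c$ affine open sets.

\begin{exe}\label{e:Sht}
\begin{enumerate}[a.]
\item Let $D$ be a division algebra, split at a place $\infty$ of degree one. Let $\cD$ be an Iwahori order at $\infty$ and maximal elsewhere, and let $\cJ$ be its radical at $\infty$. Take $r=1$, $\mu_1=1$ and $E_1\subset E_0$. Shtukas are then $\cD$-elliptic sheaves, in the formulation of \cite{Sp}, and the $M^d$ are the \emph{Drinfeld--Stuhler varieties}. {\bf PH} holds by \cite[Sections 4--6]{LRS}.
\item Let $\cD=\cJ$ be a maximal order in a division algebra. We get the $\cD$-shtukas with $r$ legs of \cite{N} and \cite{L}. {\bf PH} holds when $\deg I$ is large and $D$ is totally ramified at sufficiently many places, in terms of $n$ and $r$ (see \cite[Section 1]{N}, and \cite{L} for the exact criterion for properness).
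\end{enumerate}
\end{exe}

\subsection{Automorphic bundles}\label{s:Aut}
By Morita equivalence, $E_j^-|_{\Gamma_j}$ corresponds to a vector bundle $\h_j$ of rank $n$ on $M$. The kernel of $E_j^-|_{\Gamma_j}\to E_j^+|_{\Gamma_j}$ corresponds to a subbundle $\f_j$ of rank $\mu_j$. These are the de Rham bundle and its Hodge filtration at the $j$-th leg. Together they define a torsor under $P=\prod P_j$, where $P_j\subset\GL_n$ is the stabilizer of $R^{\mu_j}$. Put $\cN=\bigotimes_j\det\h_j$, and let $\det$ be the corresponding character of $P$.

\begin{defin}
An \emph{automorphic bundle} $\cV$ is the bundle associated with an algebraic representation $V$ of $P$ on a finite free $R$-module. It has \emph{size} $(w,m)$ if the matrix coefficients of $V\otimes\det^m$ are polynomials of degree at most $w$ in the matrix entries.
\end{defin}

Every $V$ has a size, because $\cO(P)$ is a polynomial ring with $\det$ inverted. We write $H^i(M,\cV)=\prod_dH^i(M^d,\cV)$.

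\begin{exe}
Let $n=2$ and $k_j\geqslant\ell_j\geqslant0$. A \emph{quasi-modular form} of weights $(k_j)$ and depths at most $(\ell_j)$ is a section of $\bigotimes_j\Sym^{\ell_j}\h_j\otimes\f_j^{\,k_j-\ell_j}$. This bundle has size $(\sum k_j,0)$. For the corresponding description on Drinfeld modular curves see \cite{CG}.
\end{exe}

A chain map $\vp:\cE'\to\cE$ induces filtered maps $\h_j(\cE')\to\h_j(\cE)$, linear in $\vp$. If they are isomorphisms, they induce an isomorphism $\rho(\vp):\cV(\cE')\to\cV(\cE)$. For arbitrary $\vp$, evaluating the matrix coefficients of $V\otimes\det^m$ in adapted bases gives a map
\begin{equation}\label{e:rho0}
\rho_0(\vp):(\cV\otimes\cN^m)(\cE')\longrightarrow(\cV\otimes\cN^m)(\cE).
\end{equation}
It does not depend on the bases, and it is polynomial of degree at most $w$ in $\vp$.

\section{Hecke operators}\label{s:Hecke}

\subsection{The scheme of morphisms}
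Let $B=M^d\times_RM^{d'}$, with universal shtukas $\cE$ and $\cE'$, and let $Z$ be the functor of morphisms $\cE'\to\cE$ on $B$-schemes.

\begin{prop}\label{p:Hom}
There is an integer $\delta_0$, depending only on $M$, with the following property. If $d-d'\geqslant\delta_0$, there are a vector bundle $H_0$ on $B$ of rank
\[ N=n(d-d')+\chi(X,\cD), \]
a subbundle $H\subset H_0$ of corank $e$ whose total space represents the chain maps $\cE'\to\cE$, and a linear map $\beta:H\to\Fr^*H_0$, such that
\begin{equation}\label{e:Z}
Z=\{\vp\in H\,:\,\beta(\vp)=\vp^{(q)}\}.
\end{equation}
Here $\vp^{(q)}$ is the Frobenius pull-back of $\vp$, viewed as a section of $H_0$.

For all $d$ and $d'$, the functor $Z$ is a finite $B$-scheme.
\end{prop}

\begin{proof}
Let $\cH_j=\sHom_\cD(E_j',E_j)$ and let $\cH\subset\cH_0$ be the sheaf of chain maps. Near $\Gamma_j$ we have $\cH_0=\cH_{j-1}$. The modification at $\Gamma_j$ is determined, through Morita equivalence, by a subbundle of rank $\mu_j$ or $n-\mu_j$ in the fibre of $E_{j-1}$. A section of $\cH_{j-1}$ lies in $\cH_j$ exactly when it respects these subbundles. So $\cH_0/\cH$ is a direct sum of vector bundles of ranks $\mu_j(n-\mu_j)$ on the $\Gamma_j$. In particular $\cH$ is flat over $B$ and commutes with base change.

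Twisting both shtukas by $\cO(\Delta_0)$ does not change these sheaves, while twisting $\cE'$ by $\cO(-\Delta_0)$ twists them by the ample bundle $\cO(\Delta_0)$. Serre's vanishing theorem, applied to finitely many pairs $(d,d')$, therefore gives $\delta_0$ such that $R^1\pi_*\cH=R^1\pi_*\cH_0=0$ for $d-d'\geqslant\delta_0$, where $\pi:X\times B\to B$ is the projection. Then $H=\pi_*\cH$ and $H_0=\pi_*\cH_0$ are vector bundles commuting with base change, and $H_0/H$ is locally free of rank $e$.

The map $x\mapsto\gamma x\gamma'^{-1}$ on $\cD$ has determinant $\Nrd(\gamma)^n\Nrd(\gamma')^{-n}$. Hence $\cH_0$ has degree $\deg\cD+n(d-d')$ on fibres, and Riemann--Roch gives $N$. The isomorphisms $\tau$ identify $\cH_r$ with $\sigma^*\cH_0$, so $\pi_*\cH_r=\Fr^*H_0$. Setting $\beta(\vp)=\vp_r$ gives \eqref{e:Z}.

Locally on $B$, extend linear coordinates $y_1,\dots,y_{N-e}$ on $H$ to $H_0$. The equations \eqref{e:Z} then express each $y_b^q$ as a linear form, so $Z$ is finite over $B$. For arbitrary $d,d'$, the morphisms $\cE'\to\cE$ are the morphisms $\cE'(-j\Delta_0)\to\cE$ that vanish along $j\Delta_0$, which is a closed condition. Taking $j$ large proves the last claim.
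\end{proof}

Let $\Pic(X,I)$ be the group of line bundles on $X$ trivialized along $I$. Through the level structures, the restriction $\vp|_I$ of a chain map is a section of $H^0(I,\cD)\otimes\cO$.

\begin{lem}\label{l:Norm}
There is a decomposition $B=\coprod B_L$ into open and closed subschemes, indexed by $L\in\Pic(X,I)$, such that $\cL:=\Nrd E_0\otimes(\Nrd E_0')^{-1}$ is canonically $L\boxtimes\cO$ over $B_L$. On $Z|_{B_L}$, the functions $\Nrd\vp$ and $\vp|_I$ are locally constant, with values in $H^0(X,L)$ and $H^0(I,\cD)$.
\end{lem}

\begin{proof}
The modifications and the twist by $\cJ$ change the norms of both shtukas by the same divisor. So $\tau$ induces $\sigma^*\cL\simeq\cL$, compatibly with the trivializations along $I$. Since $I\neq0$, line bundles trivialized along $I$ have no nontrivial automorphisms and admit a fine moduli scheme. The map from $B$ classifying $\cL$ factors through the Frobenius-fixed subscheme, which is the constant scheme $\Pic(X,I)$. This gives the decomposition, and the isomorphism $\sigma^*\cL\simeq\cL$ is the obvious one. For a morphism $\vp$, the coordinates of $\Nrd\vp$ and of $\vp|_I$ in $\F_q$-bases therefore satisfy $y^q=y$.
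\end{proof}

\subsection{Isogenies}
Since $R$ is local, the images of the legs contain at most $r$ closed points of $X$. An effective divisor is \emph{admissible} if it avoids these points and $I$. For admissible $\Delta$, an \emph{isogeny of divisor $\Delta$} is a morphism $\vp:\cE'\to\cE$ such that $\vp|_I=1$ and $\Nrd\vp$ has divisor $\Delta\times S$. By Lemma \ref{l:Norm}, these isogenies form an open and closed subscheme $Z_\Delta$ of the scheme of morphisms. Let $p_1,p_2:Z_\Delta\to M$ send $\vp$ to $\cE$ and to $\cE'$.

\begin{lem}\label{l:Etale}
The map $p_1$ is finite and \'etale.
\end{lem}

\begin{proof}
It is proper by Proposition \ref{p:Hom} and {\bf PH}, so it suffices to show that it is formally \'etale. An isogeny of divisor $\Delta$ into $\cE$ amounts to a locally free submodule $E'\subset E_0$ with norm divisor $\Delta\times S$ such that
\begin{equation}\label{e:Stable}
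E'=\tau(\sigma^*E'\otimes\cJ)\quad\text{near }\Delta\times S.
\end{equation}
Let $S_0\subset S$ be defined by an ideal of square zero. The Frobenius of $S$ factors through $S_0$, so the right side of \eqref{e:Stable} depends only on $E'|_{S_0}$. Thus an isogeny over $S_0$ has at most one lift. Conversely, the right side of \eqref{e:Stable} near $\Delta\times S$, glued to $E_0$ elsewhere, defines a lift.
\end{proof}

\begin{defin}
The \emph{Hecke operator} $T_\Delta$ on $H^i(M,\cV)$ is $T_\Delta f:=\Tr_{p_1}(\rho(\vp)\,p_2^*f)$.
\end{defin}

For $i=0$ this reads $T_\Delta f(\cE)=\sum_\vp\rho(\vp)f(\cE')$. For a place $v\notin\Sigma_0$, the operator $T_v$ is the usual $T_{v,1}$.

\begin{prop}\label{p:Mult}
If $\Delta$ and $\Delta'$ are admissible and have no common place in $\Sigma_0$, then $T_\Delta T_{\Delta'}=T_{\Delta+\Delta'}$.
\end{prop}

\begin{proof}
Composition is a map $Z_\Delta\times_MZ_{\Delta'}\to Z_{\Delta+\Delta'}$ of finite \'etale $M$-schemes. It is enough to show that its geometric fibres have cardinality $1$ modulo $p$. The number of factorizations of an isogeny $\vp$ is a product over places, and a place which is not common to $\Delta$ and $\Delta'$ contributes $1$.

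At a common place $v$, the map $\tau$ is bijective on the $v$-part of the cokernel of $\vp_0$. By Lang's theorem and Morita equivalence, the local factorizations correspond to the submodules of a given length of a finite $\F_v[[t]]$-module. These are the fixed points of $1+t$ on a Grassmannian over $\F_v$. Now $1+t$ has $p$-power order, and the number of points of the Grassmannian is $1$ modulo $p$.
\end{proof}

\section{The residue formula}\label{s:Res}

\subsection{A relative Euler--Jacobi theorem}
A polynomial of degree less than $(q-1)N$ sums to zero over $\F_q^N$. We need the same statement for the solutions of \eqref{e:Z}. There are now $e$ more equations than unknowns, and the missing unknowns are the coordinates of a projective variety.

In this subsection, $Y$ is a projective $R$-scheme and $B\to Y$ is any smooth projective morphism of pure relative dimension $e$ such that $B$ is covered by $c$ affine open sets. Let $H_0$ be a vector bundle of rank $N$ on $B$, let $H\subset H_0$ be a subbundle of corank $e$, let $\beta:H\to\Fr^*H_0$ be linear, and define $Z$ by \eqref{e:Z}. As before, $Z$ is finite over $B$. We omit pull-backs from the notation.

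\begin{prop}\label{p:EJ}
Suppose that $Z=Z'\sqcup Z''$, with $Z'$ \'etale over $Y$. Let $\Theta$ be a polynomial function on $H$ which restricts to $1$ on $Z'$ and to $0$ on $Z''$. Let $\cV$ and $\cV'$ be vector bundles on $Y$ and on $B$, and let $\Phi$ be a polynomial map from $H$ to $\sHom(\cV',\cV)$. If
\begin{equation}\label{e:Deg}
\deg\Phi+c\deg\Theta<(q-1)N,
\end{equation}
then $\Tr_{Z'/Y}(\Phi\cdot f|_{Z'})=0$ in $H^i(Y,\cV)$ for every $f\in H^i(B,\cV')$.
\end{prop}

\begin{proof}
We may assume $\Phi$ and $\Theta$ nonzero, so that $N\geqslant1$. Let $\bP$ be the projective completion of the total space of $H$, with hyperplane at infinity $H_\infty$. The map $\varpi:\bP\to Y$ is smooth and projective of relative dimension $e+(N-e)=N$. Put
\[ \omega=\Omega^N_{\bP/Y},\qquad\cW=\Fr^*H_0\otimes\cO(qH_\infty),\qquad\cG=\omega\otimes\det\cW. \]
The function $s=\beta(\vp)-\vp^{(q)}$ extends to a section of $\cW$. It has no zero on $H_\infty$, because $H$ is a subbundle of $H_0$. So its zero scheme is $Z$.

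\smallskip
\noindent\emph{The Jacobian.} A local frame of $H_0$ induces a frame $\varepsilon_1,\dots,\varepsilon_N$ of $\Fr^*H_0$, in which we write $s=\sum s_a\varepsilon_a$. Two such frames differ by a matrix of $q$-th powers, whose differential is zero. Hence
\[ \mathrm{Jac}=ds_1\wedge\dots\wedge ds_N\otimes\varepsilon_1\wedge\dots\wedge\varepsilon_N \]
is a well-defined section of $\cG$ on the whole total space of $H$.

Let $t_1,\dots,t_e$ be \'etale coordinates on $B$ over $Y$, and let $y_1,\dots,y_{N-e}$ be linear coordinates on $H$. The term $\vp^{(q)}$ has zero differential, so $ds_a=\sum_b(\beta_{ab}\,dy_b+y_b\,d\beta_{ab})$. Thus $ds_1\wedge\dots\wedge ds_N$ is the product of $dt_1\wedge\dots\wedge dt_e\wedge dy_1\wedge\dots\wedge dy_{N-e}$ and a homogeneous polynomial of degree $e$ in the $y_b$. Its pole along $H_\infty$ has order at most $(N-e+1)+e=N+1$. Since $\det\cW$ allows a pole of order $qN$, condition \eqref{e:Deg} shows that $\Theta^c\,\Phi\,\mathrm{Jac}$ extends to $\bP$. We obtain a class
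\[ \xi=\Theta^c\,\Phi\,\mathrm{Jac}\cdot f\in H^i(\bP,\cG\otimes\cV). \]

\smallskip
\noindent\emph{The Koszul complex.} Let $\cK=[\bigwedge^N\cW^\vee\to\dots\to\cW^\vee\to\cO]$ be the Koszul complex of $s$, in degrees $-N,\dots,0$. The natural maps $\cO\to\cK\to\det\cW^\vee[N]$ have composite zero, since $N\geqslant1$. The cohomology sheaves of $\cK$ are coherent $\cO_Z$-modules, so $\cK=\cK'\oplus\cK''$ in the derived category, according to supports. As $Z'$ is \'etale over $Y$, the $s_a$ form a regular sequence along $Z'$ and $\mathrm{Jac}$ trivializes $\cG|_{Z'}$. In particular $\cK'=\cO_{Z'}$. Tensoring with $\cG\otimes\cV$, we find that the composite
\begin{equation}\label{e:Zero}
H^i(\bP,\cG\otimes\cV)\longrightarrow H^i(Z',\cV)\oplus\mathbb H^i(\bP,\cK''\otimes\cG\otimes\cV)\longrightarrow H^{i+N}(\bP,\omega\otimes\cV)
\end{equation}
is zero. The first component of the image of $\xi$ is $\Phi\cdot f|_{Z'}$.

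We claim that the second component vanishes. The group $\mathbb H^i(\bP,\cK''\otimes\cG\otimes\cV)$ can be computed on the total space of $H$. There $\Theta$ is a function and $\Phi\,\mathrm{Jac}\cdot f$ is defined, so the second component is a multiple of $\Theta^c$. This group has a filtration whose graded pieces are subquotients of the groups
\[ H^a\big(Z'',\cH^{i-a}(\cK'')\otimes\cG\otimes\cV\big),\qquad a\geqslant0. \]
Each of these is killed by $\Theta$. They vanish for $a\geqslant c$, because $Z''$ is separated and, being finite over $B$, is covered by $c$ affine open sets. So $\Theta^c$ kills the whole group, and the claim follows.

\smallskip
\noindent\emph{The trace.} Compose \eqref{e:Zero} with the map $H^{i+N}(\bP,\omega\otimes\cV)\to H^i(Y,\cV)$ given by the Grothendieck trace $R\varpi_*\omega[N]\to\cO_Y$. By the projection formula, the resulting map $H^i(Z',\cV)\to H^i(Y,\cV)$ is induced by the composite
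\[ \varpi_*\cO_{Z'}\longrightarrow R\varpi_*\omega[N]\longrightarrow\cO_Y. \]
This is a map of sheaves. Up to a sign depending only on $N$, it sends a function $F$ to
\[ \operatorname{Res}\begin{bmatrix}F\,ds_1\wedge\dots\wedge ds_N\\ s_1,\dots,s_N\end{bmatrix}=\Tr_{Z'/Y}(F), \]
by the transitivity of the trace and the trace formula (R6) for the residue symbol (see \cite[III.9--III.10]{H} and \cite[Appendix A]{C}). Since \eqref{e:Zero} is zero, $\Tr_{Z'/Y}(\Phi\cdot f|_{Z'})=0$.
\end{proof}

\subsection{Relations among Hecke operators}
A \emph{modulus} is a divisor $\m=I+\sum_{v\in\Sigma}v$, where $\Sigma$ is a finite set of places outside $I$ containing all closed points met by the legs. Define $\bA(\Delta)$ and $\nu$ as in the Introduction. For $\cV$ of size $(w,m)$ put
\begin{equation}\label{e:W}
W:=\frac wn+(q-1)\left((cn-1)\deg\m+1-g-\frac{\chi(X,\cD)}{n}\right).
\end{equation}

\begin{thm}\label{t:Poly}
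Let $\Delta$ be effective and prime to $\m$, with $\deg\Delta\geqslant\max\{\delta_0,\deg\m+2g-1\}$. Then, for every $i$, the function $a\mapsto\nu(a)^mT_{\Delta+\dv a}$ from $\bA(\Delta)$ to $\End_RH^i(M,\cV)$ has degree at most $W$.
\end{thm}

\begin{proof}
Fix $d$ and put $d'=d-\deg\Delta$. Let $L=\cO(\Delta)$, trivialized along $I$ by the section $1$. We apply Proposition \ref{p:EJ} to $B_L\to Y=M^d$, with the bundles of Proposition \ref{p:Hom}, and with $\cV'$ the pull-back of $\cV$ from $M^{d'}$. Here $N=n\deg\Delta+\chi(X,\cD)$.

By Lemma \ref{l:Norm}, $\vp\mapsto\Nrd\vp$ is a polynomial map of degree $n$ from $H$ to $H^0(X,L)\otimes\cO$. For $a\in\bA(\Delta)$, multiplication by $a$ identifies $\cO(\Delta+\dv a)$ with $L$, respecting the trivializations along $I$. So, over $M^d$, the scheme $Z_{\Delta+\dv a}$ is the part of $Z|_{B_L}$ on which $\vp|_I=1$ and $\Nrd\vp=a$. Let
\[ Z'=\coprod_{a\in\bA(\Delta)}Z_{\Delta+\dv a}, \]
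and let $Z''$ be its complement in $Z|_{B_L}$. By Lemma \ref{l:Etale}, $Z'$ is \'etale over $Y$.

Let $\Theta=\prod(1-y^{q-1})$, where $y$ runs over the coordinates, in $\F_q$-bases, of $\vp|_I-1$ and of $(\Nrd\vp-1)|_v$ for $v\in\Sigma$. On $Z$ these coordinates are locally constant with values in $\F_q$. So $\Theta$ is $1$ on $Z'$ and $0$ on $Z''$. Moreover $\deg\Theta\leqslant(q-1)n^2\deg\m$.

We have $\cN(\cE)\otimes\cN(\cE')^{-1}=\bigotimes_jx_j^*L$, and the section $1$ of $L$ trivializes this bundle. So we may view \eqref{e:rho0} as a polynomial map from $H$ to $\sHom(\cV',\cV)$. On $Z_{\Delta+\dv a}$ the map $\vp$ acts on $\cN$ by $\nu(a)$, so there $\rho_0(\vp)=\nu(a)^m\rho(\vp)$.

The space $\bA(\Delta)$ has dimension $h=\deg\Delta-\deg\m+1-g$. Let $Q$ be a polynomial on it of degree less than $(q-1)h-W$, extended to $H^0(X,L)$ with the same degree. Put $\Phi=Q(\Nrd\vp)\rho_0(\vp)$. By \eqref{e:W},
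\[ \deg\Phi+c\deg\Theta\leqslant n\deg Q+w+c(q-1)n^2\deg\m<(q-1)N. \]
Proposition \ref{p:EJ} now gives
\begin{equation}\label{e:Rel}
\sum_{a\in\bA(\Delta)}Q(a)\,\nu(a)^m\,T_{\Delta+\dv a}=0
\end{equation}
as a map $H^i(M^{d'},\cV)\to H^i(M^d,\cV)$. This holds for every $d$, and Lemma \ref{l:RM} concludes the proof.
\end{proof}

\begin{cor}
Suppose that $m=0$ and that $\m$ contains $\Sigma_0$. Then the standard $L$-series $\prod_{v\nmid\m}(1-T_vt^{\deg v})^{-1}$, with coefficients in $\End_RH^i(M,\cV)$, is a polynomial in $t$.
\end{cor}

\begin{proof}
By Proposition \ref{p:Mult} the series is $\sum_\Delta T_\Delta t^{\deg\Delta}$. The effective divisors in the ray class of $\Delta$ are parametrized bijectively by $\bA(\Delta)$. For large $\deg\Delta$ their contributions cancel, by \eqref{e:Rel} with $Q=1$.
\end{proof}

\section{Eigenvalues}\label{s:Eigen}

\subsection{Hecke characters}
In this subsection $\m$ contains $\Sigma_0$. Let $\T\subset\End_RH^i(M,\cV)$ be the $R$-algebra generated by the $T_v$ with $v\nmid\m$. By Proposition \ref{p:Mult}, it is commutative and $\Delta\mapsto T_\Delta$ is completely multiplicative. Let $\chi:\T\to\bk$ be a ring homomorphism to an algebraically closed field. We write $\chi(\Delta)$ for $\chi(T_\Delta)$, and we use the same notation for elements of $R$ and their images in $\bk$.

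The following notion goes back to Gross \cite{Gr}; see also \cite{B1}.

\begin{defin}
Let $\Sigma'$ be a finite set of places. A homomorphism $\psi$ from the group of divisors prime to $\Sigma'$ to $\bk^\times$ is an \emph{algebraic Hecke character} if there are field embeddings $\iota_1,\dots,\iota_s:K\to\bk$ and integers $n_j$ such that $\psi(\dv a)=\prod_j\iota_j(a)^{n_j}$ for every $a\in K^\times$ which takes the value $1$ at all places of $\Sigma'$.
\end{defin}

\begin{thm}\label{t:Char}
Suppose that $\chi(v_0)\neq0$ for some place $v_0\nmid\m$. Then $\chi(v)=0$ for at most $W$ places $v\nmid\m$. Let $\Sigma'$ consist of these places and those of $\m$. There are embeddings $\iota_1,\dots,\iota_s:K\to\bk$, with $s\leqslant W$, such that
\begin{equation}\label{e:Char}
\chi(\dv a)=\nu(a)^{-m}\prod_{j=1}^s\iota_j(a)
\end{equation}
for every $a\in K^\times$ which takes the value $1$ on $\Sigma'$. In particular, $\chi$ is an algebraic Hecke character.
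\end{thm}

\begin{proof}
Let $A$ be the ring of functions regular outside $v_0$, and let $\mathfrak a\subset A$ be the ideal of $\m$. Then $1+\mathfrak a$ is the increasing union of the spaces $\bA(jv_0)$. For $a\in\bA(jv_0)$ put
\[ G(a)=\nu(a)^m\,\chi(jv_0+\dv a)\,\chi(v_0)^{-j}. \]
This does not depend on $j$. It defines a multiplicative function on $1+\mathfrak a$ with $G(1)=1$.

For $b\in\mathfrak a$ let $\partial_bG(a)=G(a+b)-G(a)$. By Theorem \ref{t:Poly}, all iterated differences of $G$ of order greater than $W$ vanish. Let $s_0\leqslant W$ be the largest order of a nonzero difference. Then
\[ \Lambda(b_1,\dots,b_{s_0})=\partial_{b_1}\cdots\partial_{b_{s_0}}G(a) \]
does not depend on $a$, is additive in each variable, and is not identically zero. Computing $\Lambda(ab_1,\dots,ab_{s_0})$ at the point $a$ and $\Lambda(b_1,\dots,b_{s_0})$ at the point $1$, we get from multiplicativity
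\[ \Lambda(ab_1,\dots,ab_{s_0})=G(a)\,\Lambda(b_1,\dots,b_{s_0})\qquad(a\in1+\mathfrak a). \]

Take tensor products over $\F_p$, and let $\mathfrak b$ be the ideal of $A^{\otimes s_0}\otimes\bk$ generated by the elements $a^{\otimes s_0}-G(a)$. We have just seen that $\Lambda$ is a nonzero linear form on the module $\mathfrak a^{\otimes s_0}\otimes\bk$ which vanishes on $\mathfrak b\cdot(\mathfrak a^{\otimes s_0}\otimes\bk)$. So $\mathfrak b$ is a proper ideal. By the Nullstellensatz there are ring homomorphisms $\iota_1,\dots,\iota_{s_0}:A\to\bk$ such that
\begin{equation}\label{e:G}
G(a)=\prod_{j=1}^{s_0}\iota_j(a)\qquad(a\in1+\mathfrak a).
\end{equation}

Let $v\neq v_0$ be a place outside $\m$. The ray class group of $A$ modulo $\mathfrak a$ is finite, so a positive power of the ideal $v$ is generated by some $a\in1+\mathfrak a$. Then $\chi(v)=0$ if and only if $G(a)=0$. By \eqref{e:G}, this happens if and only if $v=\Ker\iota_j$ for some $j$. This proves the first claim, and shows that every nonzero kernel of an $\iota_j$ belongs to $\Sigma'$.

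Number the injective $\iota_j$ as $\iota_1,\dots,\iota_s$ and extend them to $K$. Let $\m'$ be the sum of $\m$ and of the places where $\chi$ vanishes. An element $a\in K^\times$ with $a\equiv1\pmod{\m'}$ is a quotient of two elements of $A$ congruent to $1$ modulo $\m'$. The non-injective $\iota_j$ send both to $1$, so \eqref{e:G} gives \eqref{e:Char} for $a$. If $a$ merely takes the value $1$ on $\Sigma'$, then \eqref{e:Char} holds for some power $a^{p^t}$, and hence for $a$, because $\bk$ has characteristic $p$.

Finally, each leg gives a point of $X(\bk)$. If it lies over a closed point, then $a(x_j)=1$ in $\bk$. Otherwise $a\mapsto a(x_j)$ is an embedding of $K$. So \eqref{e:Char} has the required form.
\end{proof}

\subsection{Galois representations}
Keep the hypothesis of Theorem \ref{t:Char}, and rewrite \eqref{e:Char} as $\chi(\dv a)=\alpha(a)$, with $\alpha=\prod\iota_j^{n_j}$ a product of powers of embeddings. Let $\mathbf E\subset\bk$ be generated by the $\chi(v)$ and the $\iota_j(K)$. Ray class groups of $X$ are finitely generated, so $\mathbf E$ is a finitely generated field. In particular it embeds in local fields.

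\begin{cor}\label{c:Galois}
For every embedding $\lambda$ of $\mathbf E$ in a local field $\mathbf E_\lambda$, there is a continuous character $\rho_\lambda$ of the Weil group of $K$, with values in $\mathbf E_\lambda^\times$, such that for almost all $v$ it is unramified at $v$ and $\rho_\lambda(\Frob_v)=\lambda(\chi(T_v))$.
\end{cor}

\begin{proof}
We follow Weil's construction. For an id\`ele $x$, choose $a\in K^\times$ such that $ax$ is a $1$-unit at every place of $\Sigma'$, and put $\psi(x)=\chi(\dv ax)\,\alpha(a)^{-1}$. By \eqref{e:Char} this does not depend on $a$. The character $\psi$ has open kernel and restricts to $\alpha$ on $K^\times$. At $v\notin\Sigma'$ it is unramified and sends a uniformizer to $\chi(v)$.

The residue field of $\mathbf E_\lambda$ is finite, so $\lambda\iota_j$ induces a nontrivial valuation $v_j$ on $K$ and extends continuously to $K_{v_j}$. Hence
\[ x\longmapsto\lambda(\psi(x))\prod_j\lambda\iota_j(x_{v_j})^{-n_j} \]
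is a continuous character of the id\`ele class group. Class field theory turns it into $\rho_\lambda$, which has the stated properties outside $\Sigma'$ and the $v_j$.
\end{proof}

\subsection{Injectivity}
It remains to exclude the possibility that all eigenvalues are zero.

\begin{defin}\label{d:Rigid}
An admissible place $\infty$ is \emph{rigid} if, for every $j\geqslant0$ and every geometric point $\cE$ of $M$, the only isogeny into $\cE$ of divisor $nj\infty$ is the inclusion of $\cE(-j\infty)$.
\end{defin}

At a rigid place, $T_{nj\infty}$ is induced by an automorphism of the pair $(M,\cV)$, so it is bijective.

\begin{lem}\label{l:Rigid}
A place $\infty\notin I$ is rigid in each of the following cases:
\begin{enumerate}[{\bf 1.}]
\item $D_\infty$ is a division algebra, $\cD_\infty$ is its maximal order, and $\cJ=\cD$ near $\infty$;
\item $M$ and $\infty$ are as in Example \ref{e:Sht}.a.
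\end{enumerate}
\end{lem}

\begin{proof}
In case {\bf 1}, Lang's theorem identifies the $\tau$-stable lattices in the completion of $E_0$ at $\infty$ with the nonzero right ideals of $\cD_\infty$. These are the powers of the radical, and they have distinct norms.

In case {\bf 2}, the completion corresponds to a complete chain of lattices $\dots\subset L_{i-1}\subset L_i\subset\cdots$ in an $n$-dimensional space, with a semilinear bijection $\tau$ such that $\tau L_i=L_{i-1}$. If $x\in L_i\smallsetminus L_{i-1}$, then $x,\tau x,\dots,\tau^{n-1}x$ is a basis of $L_i$. So every lattice $L'$ with $\tau L'\subset L'$ is one of the $L_i$. Isogenies supported at $\infty$ are therefore shifts of the chain, and these have distinct norms.
\end{proof}

\begin{thm}\label{t:Inj}
Suppose that there is a rigid place.
\begin{enumerate}[{\bf 1.}]
\item No nonzero class in $H^i(M,\cV)$ is killed by almost all $T_v$.
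\item Let $R=\bk$ and let $\m$ contain $\Sigma_0$. The eigenvalues of every $\T$-eigenclass in $H^i(M,\cV)$ form an algebraic Hecke character. If $U$ is a finite-dimensional $\T$-stable subspace, then $T_v$ is bijective on $U$ for all $v\nmid\m$, with at most $W\dim U$ exceptions.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\infty$ be rigid, and suppose that $T_vf=0$ for almost all $v$. Choose a modulus $\m_1$ prime to $\infty$ which contains every other place of $\Sigma_0$, and such that $T_vf=0$ for all $v\neq\infty$ outside $\m_1$. Apply \eqref{e:Rel} for this modulus, with $Q=1$, $\Delta=nj\infty$ and $j$ large.

An element $a\neq1$ of $\bA(\Delta)$ is not constant and has no pole outside $\infty$. So $\Delta+\dv a=j'\infty+\Delta'$, where $\Delta'$ is nonzero and prime to $\m_1+\infty$. By Proposition \ref{p:Mult}, $T_{\Delta+\dv a}f=T_{j'\infty}T_{\Delta'}f=0$. Only the term $a=1$ remains, and we get $T_{nj\infty}f=0$. Hence $f=0$, which proves {\bf 1}.

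For {\bf 2}, part {\bf 1} shows that Theorem \ref{t:Char} applies to every eigenclass. The space $U$ carries at most $\dim U$ systems of eigenvalues. Each of them is realized by an eigenclass, so it vanishes at no more than $W$ places.
\end{proof}

\begin{rem}
Let $R=\bk$ and take $\Delta_0$ admissible. The inclusion $\cE(-\Delta_0)\subset\cE$ defines an automorphism of $H^i(M,\cV)$ commuting with $\T$. For each element of $\bk^\times$, the corresponding eigenspace is isomorphic to the sum of the $H^i(M^d,\cV)$ for $0\leqslant d<n\deg\Delta_0$. So Theorem \ref{t:Inj}.{\bf 2} applies to the whole space of classes with any given central character.
\end{rem}

\end{document}
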